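# Equivariant and global infinite loop spaces for compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two recognition principles for genuine equivariant infinite loop spaces, valid for every compact Lie group, together with their global versions for all compact Lie groups at once. The first identifies the Burnside ∞-category with a category of manifolds with vector fields. It extends the spectral Mackey functor theorems of Guillou–May and Lenz beyond finite groups. The second extends the Γ-space machine of Segal and Shimakawa.

## 1. Introduction

### 1.1 Previous results

Connective spectra are the same as grouplike coherently commutative monoids. The ultra-commutative models studied by Lenz and Schröter [LS] belong to a programme that extends this statement to equivariant and global homotopy theory. For **finite** groups the following is known.

- Connective genuine $G$-spectra are modelled by very special equivariant Γ-spaces, and by grouplike genuine $E_\infty$-spaces [Sh, CoW, MMO].
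- Genuine $G$-spectra are spectral Mackey functors on spans of finite $G$-sets [GM]; see also [Ba].
- The Γ-space and Mackey functor theorems have global analogues, due to Lenz [L1, L2].

For groups of positive dimension, finite sums cannot account for the transfers along $G/H$. Segal showed that the operadic approximation theorem fails for $G=S^1$, and equivariant Γ-spaces fail as well; see the appendix of [Bl]. Recent recognition theorems [J, KMZ] still assume that $G$ is finite.

The strongest results for compact Lie groups that I know of are these.

- Caruso and Waner [CaW] proved an approximation theorem.
- Blumberg [Bl] characterized genuine homology theories among continuous functors on all finite $G$-complexes, by excision and a Wirthmüller condition. He suggested that there should be a theory of Γ-spaces whose domain contains all orbits.
- The stable categories have universal properties [Cn, BL], and global spectra are compatible families of $G$-spectra [LNP].
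- By [SS], $G$-spectra are presheaves on the stable orbit category. That category is itself defined in terms of $G$-spectra, so the problem is to describe it independently.

We give such a description, and we construct a Segal machine of the kind Blumberg suggested.

### 1.2 Setting

We treat two cases together.

- **(E)** $G$ is a compact Lie group, a *group* means a closed subgroup of $G$, and $\mathcal D$ is the ∞-category of genuine $G$-spectra. Put $T_H=\Sigma^\infty_+G/H$.
- **(Gl)** $G=1$, a *group* means any compact Lie group, and $\mathcal D$ is Schwede's ∞-category of global spectra [S]. Put $T_H=\Sigma^\infty_+B_{\rm gl}H$.

In both cases every group comes with a homomorphism to $G$. We write $\mathcal D_{\ge0}$ for the objects with $\pi_n^H=0$ for all $n<0$ and all groups $H$. The ∞-categories of spaces and spectra are $\mathcal S$ and $\mathrm{Sp}$, and $\mathrm{Fun}^\times$ denotes functors preserving finite products.

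### 1.3 Summing over the zeros of a vector field

A zero of a vector field is a *source* if all eigenvalues of the linearization have positive real part.

**Definition.** A *$(K,H)$-flow* consists of:

- a manifold $P$ with a left $K$-action and a commuting free right $H$-action;
- a smooth map $\lambda\colon P\to G$ with $\lambda(kph)=k\lambda(p)h$, which is no datum in case (Gl);
- an invariant vector field $v$ with compact zero set, which is tangent to the $H$-orbits only where it vanishes.

A *contraction* $q\colon(P',v')\to(P,v)$ is an equivariant submersion over $G$ with $dq(v')=v\circ q$, such that on the fibre over each zero of $v$, the field $v'$ has exactly one zero, and it is a source.

We never integrate $v$, so it need not be complete. Flows compose by the balanced product $(P\times_HQ,\,v+w)$. Let $\mathrm{Flow}$ be the ∞-category whose objects are finite lists of groups, and whose mapping spaces are the classifying spaces of smooth families of matrices of flows and their contractions (§2.2). Its definition involves no representation spheres and no spectra. Zero-dimensional flows are just finite $H$-free bisets over $G$.

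**Theorem A.** *In both cases (E) and (Gl):*

1. *$\mathrm{Flow}$ is equivalent to the full subcategory of $\mathcal D$ on the finite sums of the $T_H$.*
2. *There are equivalences*
$$\mathcal D_{\ge0}\simeq\mathrm{Fun}^\times(\mathrm{Flow}^{\rm op},\mathcal S),\qquad \mathcal D\simeq\mathrm{Fun}^\times(\mathrm{Flow}^{\rm op},\mathrm{Sp}).$$
*They send $E$ to functors with values $\Omega^\infty E^H$ and $E^H$ at $H$, respectively.*

*In case (E), the flows with $P/H$ a point form the orbit category, and restriction to it corresponds to $\Omega^\infty$. Thus a $G$-space is a genuine infinite loop space if and only if its fixed point diagram extends to a product-preserving functor on $\mathrm{Flow}^{\rm op}$.*

The following examples illustrate the structure and are not used in the proofs.

- A homomorphism $K\to H$ over $G$ gives the flow $P=H$, which acts as restriction.
- For $H\le K$, the flow $P=K$ with $v=0$ acts as the transfer. The left-invariant fields given by $\xi\in(\mathfrak h^\perp)^H$ deform it to flows without zeros. This family encodes the dimension-shifting transfer.
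- The family $(x^2-t)\partial_x$ on $\mathbb R$ cancels a source against a sink. This is why Theorem A needs no grouplike condition.

### 1.4 A Segal machine

Let $\mathcal T$ be the orbit category of $G$ in case (E), and the global orbit category $\mathrm{Glo}$ in case (Gl). Let $\mathcal W_H$ be the ∞-category of finite based $H$-complexes, and $\Gamma_H\subset\mathcal W_H$ the full subcategory of finite wedges of based orbits $H/K_+$. Restriction preserves finite complexes up to equivalence [I]. So the $\mathcal W_H$ are the fibres of a cocartesian fibration $\mathcal W\to\mathcal T^{\rm op}$.

**Definition.** A *Γ-space* is a functor $X\colon\mathcal W\to\mathcal S$ such that each $X_H=X|_{\mathcal W_H}$ is the prolongation (left Kan extension) of $X|_{\Gamma_H}$. It is *special* if the following hold.

- **(S1)** The collapse maps induce $X_H(A_1\vee\dots\vee A_n)\simeq\prod_i X_H(A_i)$ for $A_i\in\Gamma_H$ and $n\ge0$.
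- **(S2)** For $K\le H$ and $L=T_{eK}(H/K)$, restriction followed by the collapse $H/K_+\to S^L$ is an equivalence $X_H(H/K_+)\to X_K(S^L)$.

It is *very special* if moreover each monoid $\pi_0X_H(S^0)$ is a group.

So the data are functors on the $\Gamma_H$, with coherent restriction maps into the prolonged functors. The target in (S2) is computed from $X|_{\Gamma_K}$ by a bar construction. For finite groups $L=0$, and we recover the usual notion of specialness.

**Theorem B.** *In both cases, the formula $X_H(A)=\Omega^\infty(E\wedge A)^H$ defines an equivalence between $\mathcal D_{\ge0}$ and the ∞-category of very special Γ-spaces. Every special Γ-space $X$ functorially determines $E\in\mathcal D_{\ge0}$ together with group completions $X_H(S^0)\to\Omega^\infty E^H$.*

The proofs of the two theorems are independent. We do not treat multiplicative structures, $V$-fold loop spaces, or the point-set questions about $\mathcal L$-spaces in [LS].

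### 1.5 Origin of the ideas

Transfers attached to vector fields appear in Becker–Gottlieb [BG]. Dold [D] and Ulrich [U] described stable cohomotopy *groups* by fixed point problems, a precursor of Theorem A at the level of $\pi_0$. The form of Theorem A is inspired by the motivic recognition principle [EHKSY], and its proof uses the sheaf method of Madsen–Weiss [MW]. Condition (S2) is Blumberg's Wirthmüller condition, imposed only on orbits.

## 2. Families of flows

### 2.1 Conventions

Manifolds are smooth, Hausdorff, second countable and without boundary. Their components may have different dimensions. A *family* over a manifold $B$ is a submersion $\pi\colon M\to B$, and $TM$ always denotes the *fibrewise* tangent bundle. Groups act fibrewise, and maps of families lie over $B$. All maps, subsets, metrics, connections and vector fields are understood to be equivariant or invariant.

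We record a family as the collection of its fibres, which are sets in a fixed universe, together with a smooth structure on their disjoint union. Pullback is then strictly functorial and commutes strictly with fibrewise constructions, and families form a sheaf. Since fibres can be relabelled, the extension problems below need only be solved up to isomorphism.

For a sheaf of sets $F$ on manifolds, let $|F|$ be the simplicial set $F(\Delta_e^\bullet)$, where $\Delta^n_e=\{\sum t_i=1\}\subset\mathbb R^{n+1}$. For a sheaf of categories $\mathcal C$, let $|\mathcal C|$ be the diagonal of $N_\bullet\mathcal C(\Delta_e^\bullet)$. Natural transformations induce homotopies.

We use the following standard facts of equivariant differential topology (see [Br, Ch. VI]).

- A closed $K$-manifold embeds in a representation, and a $K$-vector bundle on it embeds in a product bundle.
- Tubular neighbourhoods exist.
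- A continuous equivariant map can be approximated by a homotopic smooth one, relative to a closed set near which it is already smooth.
- A relatively compact open subset of a $K$-manifold embeds in a closed $K$-manifold. To see this, double a regular sublevel set of a proper function. This construction preserves freeness of the action of a subgroup.

### 2.2 The ∞-category of flows

A *$(K,H)$-flow over $B$* consists of a $K$-family $M$, a $K$-equivariant principal $H$-bundle $P\to M$, a map $\lambda\colon P\to G$ as above, and a section $v$ of $TP$. Write $\bar v$ for the induced field on $M$. We require that $v$ vanish over the zeros of $\bar v$, and that the zero set be proper over $B$. Contractions are defined as before.

Contractions compose. Indeed, the fibre of a composite over a zero contains exactly one zero. The linearization there is block triangular, with the two given linearizations on the diagonal. We obtain a sheaf of categories $\mathcal F(K,H)$.

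Let $(P,v)$ be a $(K,H)$-flow and $(Q,w)$ an $(H,J)$-flow. Give $P\times_HQ:=(P\times_BQ)/H$ the map $\lambda_P\lambda_Q$ and the field induced by $(v,w)$. Suppose $(v,w)$ is tangent to an $H\times J$-orbit at some point. Then $v$ is tangent to an $H$-orbit, so $v=0$ there. As $H$ acts freely on $P$, it follows that $w$ is tangent to a $J$-orbit, so $w=0$. Hence $P\times_HQ$ is a flow, and its zero set is the balanced product of the two zero sets.

The balanced product of contractions $q,r$ is a contraction, since its fibre over $[p,x]$ is $q^{-1}(p)\times r^{-1}(x)$.

For each $B$ we get a bicategory. Its objects are finite lists of groups, and its 1-morphisms are matrices of flows over $B$, multiplied using balanced product and disjoint union. Its 2-morphisms are matrices of contractions. Pullback acts by strict functors.

Apply the usual strictification, which replaces 1-morphisms by composable strings and is functorial for strict functors. Then apply $|-|$ to the morphism categories. The resulting simplicial category defines $\mathrm{Flow}$, and
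$$\mathrm{Flow}\big((K_a)_a,(H_b)_b\big)\simeq\prod_{a,b}|\mathcal F(K_a,H_b)|.$$
Concatenation of lists is a biproduct, so $\mathrm{Flow}$ is semiadditive.

### 2.3 Two extension lemmas

From now on, in every extension problem, $B$ is a closed manifold, $C\subset B$ is closed, and $B'$ is an open neighbourhood of $C$, which we may shrink. A *cutoff* is a smooth function $\chi\colon B\to[0,1]$ supported in $B'$ and equal to $1$ near $C$.

Two elements of $F(B)$ are *concordant rel $C$* if they are the two ends of an element of $F(B\times\mathbb R)$ that is constant in $t$ near $t\le0$, near $t\ge1$ and near $C\times\mathbb R$.

**Lemma 2.1.** *Let $f\colon F_j\to F'_j$, $j\ge0$, be a map of sequences of sheaves of sets. Suppose that for every $y\in F'_j(B)$ with a lift $x\in F_j(B')$ there is, after increasing $j$, an element $\tilde x\in F_j(B)$ which agrees with $x$ near $C$ and whose image is concordant to $y$ rel $C$. Then $\operatorname{colim}|F_j|\to\operatorname{colim}|F'_j|$ is a weak equivalence.*

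*Proof.* By [MW, Prop. 2.17], $\pi_n(|F|,z)$ is the set of elements of $F(S^n)$ equal to $z$ near the base point, up to concordance rel the base point. Taking $(B,C)=(*,\emptyset)$ and $(S^n,*)$ gives surjectivity.

For injectivity, take a concordance between $fx_0$ and $fx_1$ and pull it back to $B=S^n\times S^1$ along $\theta\mapsto2\cos\theta$. It has a lift near $C=S^n\times\{0,\pi\}\cup *\times S^1$, given by $x_1$, $x_0$ and $z$. The element $\tilde x$ then yields a concordance between $x_0$ and $x_1$. ∎

**Lemma 2.2.** *Let $p\colon N\to X$ be a map of families over $B$. Let $a$ be a section of a vector bundle on $N$ whose zero set is proper over $X$. Call a bundle metric* adapted *if $(p,|a|)\colon N\to X\times\mathbb R$ is proper. Then an adapted metric $g$ over $B'$ agrees near $C$ with an adapted metric over $B$.*

*Proof.* Choose a closed neighbourhood $D$ of the zero set that is proper over $X$, and a proper function $\rho\ge0$ on $N$. Rescale any metric to a metric $g'$ with $|a|_{g'}\ge\rho$ outside $D$. Then $g'$ is adapted. So is $\chi g+(1-\chi)g'$, because for this metric
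$$\{|a|^2\le R\}\subset\{\chi\ge\tfrac12,\ |a|_g^2\le2R\}\cup\{|a|_{g'}^2\le2R\}.\qquad∎$$

## 3. How flows act on a spectrum

After adding metrics and connections, flows act on spectra by an explicit formula. We show in §5 that these additional data do not change the ∞-category.

### 3.1 Thickenings

A *Riemannian family* is a family $M$ with a metric on $TM$. A *thickening* $(q,e)\colon M'\to M$ consists of a fibrewise Riemannian submersion $q$ and a section $e$ of $\ker dq$ such that:

- **(T1)** on each fibre of $q$, the field $e$ has exactly one zero, and it is a source;
- **(T2)** the map $(q,|e|)\colon M'\to M\times\mathbb R$ is proper.

Write $(-)^h$ for horizontal lift along a Riemannian submersion. Thickenings compose associatively by $(q,e)(q',e')=(qq',\,e^h+e')$. Condition (T1) for the composite follows as for contractions. Condition (T2) follows from $|e^h+e'|^2=|e|^2+|e'|^2$.

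### 3.2 Riemannian flows

Call a $(K\times H)$-family *bounded* if, locally on $B$, it embeds in a closed $(K\times H)$-manifold with free $H$-action. For $K$-families we take $H=1$. Boundedness is preserved by pullback, finite disjoint union and balanced product.

A *Riemannian flow* is a flow with $P$ bounded, together with a metric on $TM$ and a fibrewise connection $T^hP\subset TP$. We require that $v$ be horizontal and that $(\pi,|\bar v|)\colon M\to B\times\mathbb R$ be proper.

A morphism is a bundle map $P'\to P$ that preserves $\lambda$ and the connections and covers a thickening $(q,e)$ with $\bar v'=\bar v^h+e$. Such a morphism is a contraction. This defines a sheaf of categories $\mathcal R(K,H)$ with a forgetful functor to $\mathcal F(K,H)$.

For a Riemannian $H$-family $N$, the connection gives a splitting
$$T_{[p,x]}(P\times_HN)=T_p^hP\oplus T_xN.\tag{3.1}$$
We use the sum metric. Given a morphism $P'\to P$ covering $(q,e)$ and a thickening $(r,f)\colon N'\to N$, the map $P'\times_HN'\to P\times_HN$ has derivative $dq\oplus dr$ with respect to (3.1). Together with the field $(e,f)$ it is therefore a thickening, and this construction is functorial in both variables.

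Give a composite $P\times_HQ$ of Riemannian flows this metric and the connection $T^hP\oplus T^hQ$. The associativity and unit isomorphisms preserve all these data. As in §2.2 we obtain an ∞-category $\mathrm{Flow}^R$ and a functor $\mathrm{Flow}^R\to\mathrm{Flow}$.

### 3.3 Cycles

Let $E$ be an orthogonal spectrum with $G$-action, with structure maps $\sigma\colon S^U\wedge E(V)\to E(U\oplus V)$. Recall that $\mathcal D$ is the localization of the category of such $E$ at the maps that induce isomorphisms on $\pi_*^H$ for all groups $H$ [MM, S].

An *$E$-cycle for $K$* over $B$ is a bounded Riemannian $K$-family $M$ with a continuous invariant section $s(x)\in E(T_xM)$ that *vanishes at infinity*. To explain this condition, regard $s$, in fibre dimension $n$, as a map from the orthonormal frame bundle to $E(\mathbb R^n)$. We require that the preimage of every closed set not containing the base point be proper over $B$.

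A morphism $(M',s')\to(M,s)$ is a thickening $(q,e)$ such that
$$s'(x)=\sigma\big(e(x)\wedge s(qx)\big)\in E(\ker d_xq\oplus T_{qx}M)=E(T_xM').\tag{3.2}$$
This defines a sheaf of categories $\mathcal Z_E(K)$. A Riemannian $(K,H)$-flow acts on a cycle $(N,s)$ for $H$ by
$$P\cdot(N,s)=\Big(P\times_HN,\ \ [p,x]\mapsto\lambda(p)\cdot\sigma\big(v(p)\wedge s(x)\big)\Big).\tag{3.3}$$
The section is well defined and $K$-invariant because $\lambda$ is equivariant.

The sections in (3.2) and (3.3) automatically vanish at infinity. To see this, work over a compact subset of $B$. There the values of $s$ in frames, together with the base point, form a compact set $A$. Consider the map
$$(G\times O(m+n))_+\wedge S^m\wedge A\to E(\mathbb R^{m+n}).$$
The preimage of a closed set missing the base point is compact and misses the base point. On it, the $\mathbb R^m$-coordinate is bounded and the $A$-coordinate stays in a compact subset of $A\setminus\{*\}$. The claim now follows from properness of $|e|$ or $|\bar v|$, respectively.

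Associativity and naturality of $\sigma$ show that (3.3) is functorial in both variables, and that the canonical associativity and unit diffeomorphisms are isomorphisms of cycles.

We can therefore adjoin to the bicategory of Riemannian flows an object $\star$, with $\hom((K_a)_a,\star)=\prod_a\mathcal Z_E(K_a)$ and with only the identity going out of $\star$. Maps of spectra induce strict functors. After strictifying and applying $|-|$, the maps into $\star$ form a product-preserving presheaf
$$\Theta E\colon(\mathrm{Flow}^R)^{\rm op}\to\mathcal S,\qquad\Theta E(K)\simeq|\mathcal Z_E(K)|,$$
which is functorial in $E$.

### 3.4 The generators

Fix a group $H$. Let $W_H=0$ in case (E), and let $W_H$ be a faithful $H$-representation in case (Gl). With $\mathbf L$ denoting linear isometric embeddings, $H$ acts freely on $\mathbf L(W_H,V)\times G$. The quotient $Y(V)$ is a closed manifold, and
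$$T_H(V)=S^V\wedge Y(V)_+.$$
We use the following standard facts ([MM]; [S, Thm. 4.4.3]).

**(R)** The $T_H$ are connective compact generators of the presentable stable ∞-category $\mathcal D$. Evaluation at the class $t_H$ of the map $S^{W_H}\to T_H(W_H)$, $w\mapsto w\wedge[\mathrm{id},1]$, is a bijection $[T_H,E]\to\pi_0^HE$.

Let $\mathcal R^+(K,H)$ consist of Riemannian flows with an isometric bundle embedding $\iota\colon P\times_HW_H\to TM$. For morphisms we require in addition that $\iota'=\iota^h$. Regard $\iota(p)$ as an element of $\mathbf L(W_H,T_xM)$, for $p$ over $x$. The formula
$$s(x)=\bar v(x)\wedge[\iota(p),\lambda(p)]$$
then defines a functor $\gamma\colon\mathcal R^+(K,H)\to\mathcal Z_{T_H}(K)$.

## 4. Embedding in representations

Fix $K$, and let $\mathcal C$ be one of $\mathcal F(K,H)$, $\mathcal R(K,H)$, $\mathcal R^+(K,H)$ and $\mathcal Z_E(K)$. We call the last three the *Riemannian cases*. Every object has an underlying $K$-family $M$.

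For a $K$-representation $V$, let $\mathcal C^V$ be the sheaf of sets of objects equipped with an open embedding $M\subset B\times V$. The embedding need not be isometric.

For another representation $W$, the projection $M\times W\to M$ with the Euler field $e(w)=w$ defines an object $\Sigma^Wu$ and a morphism $\Sigma^Wu\to u$. This gives $\Sigma^W\colon\mathcal C^V\to\mathcal C^{V\oplus W}$. Choose representations $0=V_0\subset V_1\subset\cdots$ exhausting a complete $K$-universe.

**Lemma 4.1.** *Let $c\in\mathcal C(B)$, and let $u\to c|_{B'}$ be a morphism with $u\in\mathcal C^V(B')$. For some $W$ there is a morphism $\tilde u\to c$, with $\tilde u\in\mathcal C^{V\oplus W}(B)$, that agrees near $C$ with $\Sigma^Wu\to u\to c$.*

*Proof.* Let $q\colon U\to M$ be the underlying submersion, with $U\subset B'\times V$ open. In the Riemannian cases put $Z=M$, and let $e$ be the field of the thickening. For $\mathcal F$, let $Z$ be the zero set of $\bar v$, which is compact. In this case choose a horizontal complement to $\ker dq$ and put $e=\bar v_U-\bar v^h$. In all cases:

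> $(*)$ On each fibre of $q$ over $Z$, the field $e$ has exactly one zero, and it is a source.

By the implicit function theorem, the sources of $e$ form a submanifold $S\subset U$ on which $q$ is a local diffeomorphism. So $(*)$ implies that the zeros of $e$ over $Z$ map homeomorphically to $Z|_{B'}$.

It suffices to extend over $B$ the triple $(U,q,e)$ subject to $(*)$. Indeed, horizontal complements extend by convex combination. In the Riemannian cases, the metric on $\ker dq$ extends subject to (T2) by Lemma 2.2. All remaining structure on $\tilde u$ is then determined by pullback and by the formulas defining morphisms. For $\mathcal F$, its zero set is homeomorphic to $Z$, hence compact. We extend the triple in three steps.

*Step 1: the section of sources.* In the Riemannian cases put $M^\circ=M$. Then $S$ is the image of a section $i\colon M^\circ|_{B'}\to U$ of $q$.

For $\mathcal F$, recall that a local diffeomorphism which is injective on a compact set is injective near that set. Hence, after shrinking $B'$, there are a relatively compact open neighbourhood $M^\circ$ of $Z$ and a section $i\colon M^\circ|_{B'}\to S$.

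In either case $M^\circ$ is bounded. Patching local embeddings by a finite partition of unity on $B$ gives an embedding $j\colon M^\circ\to B\times W$ over $B$. For a cutoff $\chi$, use fibrewise scalar multiplication to form
$$(\chi i,\,(1-\chi)j)\colon M^\circ\to B\times(V\oplus W).$$
This is an embedding over each of the open sets $\{\chi>0\}$ and $\{\chi<1\}$, so it is an embedding. Near $C$ it equals $(i,0)$.

Replace $u$ by $\Sigma^Wu$ and shrink $B'$. We may now assume that $i$ extends to an embedding $i\colon M^\circ\to B\times V$.

*Step 2: the submersion.* Let $r\colon O\to M^\circ$ be the retraction of a fibrewise tubular neighbourhood of $i$. With a new cutoff, put
$$\tilde q(x)=r\big(\chi\cdot iq(x)+(1-\chi)\cdot ir(x)\big).$$
Define this for those $x\in O$ which either lie over $B\setminus\operatorname{supp}\chi$, or lie in $q^{-1}(M^\circ)$ and have the displayed convex combination in $O$. These points form an open neighbourhood of $i(M^\circ)$.

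Since $\tilde qi=\mathrm{id}$, the map $\tilde q$ is a submersion on a smaller neighbourhood $O_1$. Replace $B'$ by the interior of $\{\chi=1\}$. Over $B'$ we then have $O_1\subset U$ and $\tilde q=q$.

*Step 3: the field.* For $x\in O_1$, let $e_0(x)$ be the orthogonal projection of $x-i\tilde q(x)\in V$ onto $\ker d_x\tilde q$. This field vanishes on $i(M^\circ)$, and there its linearization along the fibres of $\tilde q$ is the identity.

With a new cutoff, put $\tilde e=\chi e+(1-\chi)e_0$. It vanishes on $i(M^\circ)$. Its eigenvalues there are $1$ or of the form $\chi\mu+1-\chi$ with $\operatorname{Re}\mu>0$. So $i(M^\circ)$ consists of sources, and it is open in the zero set of $\tilde e$. Removing the other zeros from $O_1$ leaves an open set $O_2$.

Replace $B'$ once more by the interior of $\{\chi=1\}$. The pairs $(\tilde q,\tilde e)$ and $(q,e)$ glue over $\tilde U=O_2\cup U|_{B'}$. The result satisfies $(*)$, and over $B'$ it equals $(U,q,e)$. ∎

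**Proposition 4.2.** *There is a zigzag of weak equivalences*
$$\operatorname{colim}_j|\mathcal C^{V_j}|\simeq|\mathcal C|,$$
*which on each $|\mathcal C^{V_j}|$ is homotopic to the map forgetting the embedding. It is natural for functors that preserve underlying families and commute with the $\Sigma^W$.*

*Proof.* Let $Q^V_p$ be the sheaf of chains $u\to c_0\to\dots\to c_p$ in $\mathcal C$ with $u\in\mathcal C^V$. The $c_i$ make it a simplicial sheaf, and there are projections
$$\mathcal C^V\longleftarrow Q^V_\bullet\longrightarrow N_\bullet\mathcal C.$$
Precomposition with $\Sigma^Wu\to u$ defines maps $Q_\bullet^V\to Q_\bullet^{V\oplus W}$ compatible with both projections.

The left projection is a weak equivalence on every $B$, since its fibre over $u$ is the nerve of the undercategory of $u$. For each $p$, the right projection induces a weak equivalence $\operatorname{colim}_j|Q_p^{V_j}|\to|N_p\mathcal C|$, by Lemma 2.1 and Lemma 4.1 applied to $c_0$. Now take diagonals. ∎

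## 5. Proof of Theorem A

Let $\mathcal O_E^V(B)$ be the set of continuous based $K$-maps $B_+\wedge S^V\to E(V)$. Then $|\mathcal O_E^V|$ is naturally weakly equivalent to $\mathrm{map}^K(S^V,E(V))$.

On an open set $M\subset B\times V$, write a metric as $g_x=\langle A_x-,-\rangle$. Then $A_x^{1/2}$ is an equivariant isometric trivialization of $TM$. It turns the section of a cycle into a map $M\to E(V)$. The section vanishes at infinity if and only if the extension of this map by the base point is continuous on $B\times S^V$. This defines
$$\kappa\colon\mathcal Z_E(K)^V\to\mathcal O_E^V,$$
which is natural in $E$ and commutes with stabilization.

**Proposition 5.1.** *There is a natural equivalence*
$$\Theta E(K)\simeq\operatorname{hocolim}_j\mathrm{map}^K(S^{V_j},E(V_j)).$$

*Proof.* By Proposition 4.2 it suffices to apply Lemma 2.1 to $\kappa$. A lift of $f\in\mathcal O^V_E(B)$ is an open set $M\subset B\times V$ outside which $f$ is the base point, together with a metric $g$ on $TM$. Given a lift over $B'$, take
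$$M\cup\big((B\setminus\operatorname{supp}\chi)\times V\big)$$
with the metric $\chi g+(1-\chi)\langle-,-\rangle$. ∎

**Proposition 5.2.** *The three functors*
$$\mathcal F(K,H)\longleftarrow\mathcal R(K,H)\longleftarrow\mathcal R^+(K,H)\xrightarrow{\ \gamma\ }\mathcal Z_{T_H}(K)$$
*induce weak equivalences on $|-|$.*

*Proof.* All three preserve underlying families and commute with stabilization. By Proposition 4.2, it suffices to verify the hypothesis of Lemma 2.1 for embedded objects.

*(a) The functor $\mathcal R\to\mathcal F$.* We are given an embedded flow over $B$ that is Riemannian over $B'$. Choose a relatively compact open neighbourhood $M_0$ of the zero set, and an open set $B''\supset C$ with closure in $B'$. Put $M_1=M_0\cup M|_{B''}$.

The family $(M_1\times\mathbb R)\cup(M\times(-\infty,\frac12))$ is a concordance rel $C$ from the flow to its restriction to $M_1$. That restriction is bounded, both over $B'$ and over $B\setminus\overline{B''}$.

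Extend the connection by convex combination, and the metric by Lemma 2.2. Finally, deform $v$ linearly to the horizontal lift of $\bar v$. Both fields lift $\bar v$ and vanish over its zeros, and they agree near $C$. So this deformation is a concordance of flows rel $C$.

*(b) The functor $\mathcal R^+\to\mathcal R$.* We are given $u\in\mathcal R^V(B)$ and an embedding $\iota$ over $B'$. By boundedness, $P\times_HW_H$ embeds isometrically in a product bundle locally on $B$. Patch finitely many such embeddings using functions $\chi_a$ with $\sum\chi_a^2=1$. This gives an isometric embedding $\iota'\colon P\times_HW_H\to M\times W$ for some $K$-representation $W$.

On $\Sigma^Wu$ use the embedding $(\cos\theta\cdot\iota,\ \sin\theta\cdot\iota')$, where $\theta=(1-\chi)\pi/2$. Near $C$ it is the stabilization of $\iota$.

*(c) The functor $\gamma$.* By the proof of Proposition 5.1 it suffices to treat $\kappa\gamma$. The space $T_H(V)$ is the one-point compactification of $V\times Y(V)$, and $Y(V)$ is compact. An element of $\mathcal O^V_{T_H}(B)$ is therefore the same as an open set $M\subset B\times V$ with a continuous map
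$$(a,y)\colon M\to V\times Y(V)$$
such that $(\pi,a)$ is proper.

Suppose it has a lift over $B'$. Then $M|_{B'}$ is the underlying family of the lift, and $(a,y)$ is smooth there. Deform $(a,y)$ to a smooth map, keeping it fixed over a neighbourhood of $C$ and moving $a$ by at most $1$. Properness persists throughout, so this is a concordance rel $C$.

Extend the metric by convex combination. Let $P$ be the pullback of $\mathbf L(W_H,V)\times G\to Y(V)$ along $y$; it is bounded. Its two coordinates define $\iota$, after composing with $A^{-1/2}$, and $\lambda$. Near $C$ this is canonically the given bundle. Extend the connection, and let $v$ be the horizontal lift of $A^{-1/2}a$. This is the required lift. ∎

In particular $\mathrm{Flow}^R\to\mathrm{Flow}$ is an equivalence, and we identify the two.

*Proof of Theorem A.* The right side of Proposition 5.1 is naturally a loop space, with homotopy groups $\pi_n^KE$ for $n\ge0$. So $\Theta$ inverts weak equivalences and descends to a functor
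$$\Theta\colon\mathcal D\to\mathrm{Fun}^\times(\mathrm{Flow}^{\rm op},\mathcal S).$$
By the same formula, $\Theta$ preserves finite products and loop objects.

*Step 1: $\Theta T_H$ is represented by $H$.* Let $\tau\in\mathcal R^+(H,H)$ be the bundle $W_H\times H\to W_H$, with actions $k(w,h')h=(kw,kh'h)$. Give it the product connection and the Euler field, and set $\lambda(w,h')=h'$ and $\iota(w,h')=h'$. The cycle $\gamma\tau$ represents $t_H$.

The Yoneda map $\mathrm{Flow}(-,H)\to\Theta T_H$ determined by $\gamma\tau$ is induced by $P\mapsto P\cdot\gamma\tau$. By (3.3), this functor is the composite
$$\mathcal R(K,H)\xrightarrow{\ -\times_H\tau\ }\mathcal R^+(K,H)\xrightarrow{\ \gamma\ }\mathcal Z_{T_H}(K),$$
where $\iota$ maps into the second summand of (3.1).

The projection $\tau\to H$ is a morphism of Riemannian flows. So $-\times_H\tau$ followed by the forgetful functor $\mathcal R^+\to\mathcal R$ has a natural transformation to the identity. Proposition 5.2 now shows that both displayed functors are weak equivalences. Hence
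$$\mathrm{Flow}(-,H)\xrightarrow{\ \simeq\ }\Theta T_H,\qquad\mathrm{id}\mapsto t_H.\tag{5.1}$$

*Step 2: maps out of $T_H$.* By (5.1), the map $\mathrm{Map}(T_H,E)\to\mathrm{Map}(\Theta T_H,\Theta E)$ identifies with evaluation at $t_H$,
$$\mathrm{Map}(T_H,E)\to\Theta E(H).$$
By (R) it is bijective on $\pi_0$ for every $E$. Applying this to $\Omega^nE$ shows that it is bijective on all homotopy groups at the base point. It is a loop map, since $E\simeq\Omega\Sigma E$. So it is an equivalence.

*Step 3: part (1).* The target of $\Theta$ is semiadditive because $\mathrm{Flow}$ is [GGN, §2]. So $\Theta$ preserves finite sums. Let $\mathcal A\subset\mathcal D$ be the full subcategory of finite sums of the $T_H$. By Steps 1 and 2, $\Theta$ maps $\mathcal A$ fully faithfully onto the representable presheaves. This proves (1), and Step 2 identifies $\Theta E$ with $\mathrm{Map}(-,E)|_{\mathcal A}$.

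*Step 4: part (2).* This step is the usual Morita argument. Since $\mathcal A$ is additive, $\Omega^\infty$ induces an equivalence [GGN, §2]
$$\mathrm{Fun}^\times(\mathcal A^{\rm op},\mathrm{Sp}_{\ge0})\simeq\mathrm{Fun}^\times(\mathcal A^{\rm op},\mathcal S).$$
For $A\in\mathcal A$, the mapping spectrum functor $\mathrm{map}(-,A)$ has connective values on $\mathcal A$ by (R). It therefore corepresents evaluation at $A$ on $\mathrm{Fun}^\times(\mathcal A^{\rm op},\mathrm{Sp})$.

The functor $E\mapsto\mathrm{map}(-,E)|_{\mathcal A}$ preserves colimits, since the objects of $\mathcal A$ are compact. By the preceding paragraph it maps a set of compact generators fully faithfully onto a set of compact generators. So it is an equivalence $\mathcal D\simeq\mathrm{Fun}^\times(\mathcal A^{\rm op},\mathrm{Sp})$. It matches $\mathcal D_{\ge0}$ with the functors that have connective values. This proves (2).

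*Step 5: the underlying $G$-space.* In case (E), consider flows with $M=B$. The map $\lambda$ identifies such a flow with the pullback of $G\to G/H$ along a smooth map $B\to(G/H)^K$. So these flows form the orbit category.

Cycles with $M=B$ are continuous maps $B\to E(0)^K$, and on them (3.3) is the usual action of the orbit category. This gives a natural map from the fixed point diagram of $E(0)$ to the restriction of $\Theta E$. Under Proposition 5.1 it is the inclusion of the term $j=0$. It is therefore an equivalence when $E$ is a $G$-Ω-spectrum. ∎

## 6. Proof of Theorem B

### 6.1 Input

We use the following results of [LNP]. Call a morphism of $\mathcal T$ *injective* if the underlying homomorphism is; in case (E) all morphisms are.

- The orbit category $\mathrm{Orb}_J$ is the full subcategory of $\mathcal T_{/J}$ on the injective morphisms. The $J$-spaces are presheaves on it, and restriction along $\alpha\colon K\to J$ is induced by image factorization. In particular, for $J'\le J$,
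$$(\alpha^*(J/J'))^K\simeq\operatorname{fib}_\alpha\big(\mathcal T(K,J')\to\mathcal T(K,J)\big).\tag{6.1}$$
- Inverting representation spheres gives a diagram $H\mapsto\mathrm{Sp}_H$ on $\mathcal T^{\rm op}$ of symmetric monoidal ∞-categories and left adjoints $\alpha^*$.
- Let $\mathrm{Lax}$ be the ∞-category of sections of the associated cocartesian fibration. Its objects are families $E_H\in\mathrm{Sp}_H$ with coherent maps $\alpha^*E_H\to E_K$. Then $\mathcal D\subset\mathrm{Lax}$ is the full subcategory where these maps are equivalences for all injective $\alpha$.

Let $\mathcal L$ be the ∞-category of functors $X\colon\mathcal W\to\mathrm{Sp}$ such that each $X_H$ preserves finite colimits. It is stable and presentable. Let $\mathcal L^w\subset\mathcal L$ be the stable subcategory defined by (S2).

The functors $(-)^H$ are right adjoint to the unit functors $\mathrm{Sp}\to\mathrm{Sp}_H$, so they assemble to a functor on the total category of the fibration [HA, 7.3.2.6]. This defines
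$$\Psi\colon\mathrm{Lax}\to\mathcal L,\qquad(\Psi E)_H(A)=(E_H\wedge A)^H.$$
The Wirthmüller isomorphism [S, Thm. 3.2.15] says that restriction followed by collapse is an equivalence $(F\wedge H/K_+)^H\to(F\wedge S^L)^K$ for every $H$-spectrum $F$. Hence $\Psi(\mathcal D)\subset\mathcal L^w$.

Limits and colimits in $\mathcal D$ are computed componentwise, and finite complexes are stably dualizable. So $\Psi\colon\mathcal D\to\mathcal L$ preserves limits and colimits, and it has a left adjoint $\Lambda$. It is conservative, since $(\Psi E)_H(S^0)=E^H$.

### 6.2 The stable statement

Functors $\mathcal W_K\to\mathrm{Sp}$ that preserve finite colimits are the same as functors $\mathrm{Orb}_K\to\mathrm{Sp}$. For such a functor $Y$, put
$$\phi(Y)=\operatorname{cofib}\Big(\operatorname*{colim}_{K/K'\text{ proper}}Y(K/K'_+)\to Y(S^0)\Big).$$
For $X\in\mathcal L$ put $\phi^KX=\phi(X_K)$. By isotropy separation, $\phi^K\Psi E$ is the geometric fixed point spectrum $\Phi^KE_K$.

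**Lemma 6.1.** *Let $X\in\mathcal L^w$. If all $\phi^KX$ vanish, then $X=0$. If all $X_K(S^0)$ are connective, then all values of $X$ are connective.*

*Proof.* Compact Lie groups satisfy the descending chain condition on closed subgroups, so we can argue by induction on $K$. For a proper subgroup $K'$, the spectrum $X_K(K/K'_+)\simeq X_{K'}(S^L)$ is zero, respectively connective. In the first case it follows that $X_K(S^0)=\phi^KX=0$. Finally, the based orbits generate $\mathcal W_K$ under finite colimits. ∎

**Lemma 6.2.** *For every $X\in\mathcal L$, the unit $X\to\Psi\Lambda X$ induces an equivalence on every $\phi^K$.*

*Proof.* We compare the right adjoints of $\phi^K$ and of $E\mapsto\Phi^KE_K$. Write $\Psi_K(F)=(F\wedge-)^K$ for $F\in\mathrm{Sp}_K$.

The right adjoint $\rho$ of $\phi$ sends a spectrum $Z$ to the functor with value $Z$ on $K/K$ and value $0$ on proper orbits. The right adjoint $\Xi$ of $\Phi^K$ is fully faithful, and $\Xi Z$ restricts to zero on proper subgroups. Consider the canonical map $\Psi_K\Xi Z\to\rho Z$. Both sides vanish on proper orbits. The map is an equivalence after applying $\phi$, because both counits are equivalences. So it is an equivalence.

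The right adjoints of evaluation at $K$, on $\mathrm{Lax}$ and on $\mathcal L$, are relative and ordinary right Kan extension:
$$(RF)_J=\lim_{\alpha\in\mathcal T(K,J)}\alpha_*F,\qquad(R'Y)_J(A)=\lim_{\alpha\in\mathcal T(K,J)}Y(\alpha^*A).$$
Since $A$ is dualizable, the canonical map $\Psi RF\to R'\Psi_KF$ is, at $(J,A)$, the limit of the projection formula maps
$$(\alpha_*F\wedge A)^J\to(F\wedge\alpha^*A)^K,$$
and these are equivalences.

We claim that $E=R\,\Xi Z$ lies in $\mathcal D$. For a based $J$-space $A$, adjunction gives
$$\mathrm{map}(\Sigma^\infty A,E_J)\simeq\lim_{\alpha\in\mathcal T(K,J)}\mathrm{map}\big(\Sigma^\infty(\alpha^*A)^K,Z\big).$$
For a subgroup $i\colon J'\le J$, the map $(E_J)^{J'}\to(E_{J'})^{J'}$ is thus obtained by applying $\mathrm{map}(\Sigma_+^\infty-,Z)$ to
$$\mathcal T(K,J')\to\operatorname*{colim}_{\alpha\in\mathcal T(K,J)}(\alpha^*(J/J'))^K,\qquad\beta\mapsto(i\beta,\,eJ').$$
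This is an equivalence by (6.1). For $J''\le J'$, apply two-out-of-three to
$$(E_J)^{J''}\to(E_{J'})^{J''}\to(E_{J''})^{J''}.$$
It follows that $i^*E_J\to E_{J'}$ is an equivalence, which proves the claim.

Therefore
$$\begin{aligned}\mathrm{Map}(\phi^K\Psi\Lambda X,Z)&\simeq\mathrm{Map}(\Lambda X,R\,\Xi Z)\simeq\mathrm{Map}(X,\Psi R\,\Xi Z)\\&\simeq\mathrm{Map}(X,R'\rho Z)\simeq\mathrm{Map}(\phi^KX,Z).\end{aligned}$$
The comparison $\Psi R\,\Xi Z\to R'\rho Z$ is adjoint to the counit $\phi^K\Psi R\,\Xi Z\to Z$. Hence the composite equivalence is induced by the unit $X\to\Psi\Lambda X$. ∎

**Proposition 6.3.** *The functor $\Psi\colon\mathcal D\to\mathcal L^w$ is an equivalence.*

*Proof.* For $X\in\mathcal L^w$, the fibre of the unit lies in $\mathcal L^w$. It vanishes by Lemmas 6.2 and 6.1. An adjunction with invertible unit and conservative right adjoint is an equivalence. ∎

### 6.3 From spectra to spaces

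Let $\mathcal L'$ consist of the functors $X\colon\mathcal W\to\mathcal S$ for which each $X_H$ is reduced and excisive. The zero section of $\mathcal W\to\mathcal T^{\rm op}$ is left adjoint to the projection, so $\lim_{\mathcal W}X\simeq\lim_HX_H(*)\simeq*$. Thus the terminal object of $\mathcal L'$ is also initial. The loop functor of $\mathcal L'$ has the inverse $X\mapsto X\circ\Sigma$. Hence $\mathcal L'$ is stable, and
$$\Omega^\infty\colon\mathcal L=\mathrm{Sp}(\mathcal L')\to\mathcal L'\tag{6.2}$$
is an equivalence.

**Lemma 6.4.** *For a functor $Y\colon\mathcal W_H\to\mathcal S$, the following are equivalent.*

1. *$Y$ is prolonged from $\Gamma_H$ and satisfies (S1), and all the monoids $\pi_0Y(H/K_+)$ are groups.*
2. *$Y\simeq\Omega^\infty\tilde Y$ for a functor $\tilde Y\colon\mathcal W_H\to\mathrm{Sp}_{\ge0}$ that preserves finite colimits.*

*Proof.* The objects of $\Gamma_H$ are compact projective generators of based $H$-spaces. So prolongation is the unique extension that preserves sifted colimits. It preserves all colimits when the original functor preserves finite coproducts [HTT, 5.5.8.15, 5.5.8.22]. Moreover, $\Omega^\infty\colon\mathrm{Sp}_{\ge0}\to\mathcal S$ preserves sifted colimits [HA, 1.4.3.9]. This proves that (2) implies (1).

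Assume (1). For $A\in\Gamma_H$, the functor $n_+\mapsto Y(n_+\wedge A)$ is a very special Γ-space in Segal's original sense. By the nonequivariant recognition principle, $Y|_{\Gamma_H}$ lifts to $\mathrm{Sp}_{\ge0}$. The lift preserves finite coproducts by (S1). Its prolongation is the required $\tilde Y$. ∎

*Proof of Theorem B.* Let $X$ be very special. We show by induction on $H$ that $X_H$ satisfies the conditions of Lemma 6.4.

For a proper subgroup $K$, the equivalence (S2) is the case $n=1$ of a natural map
$$X_H(n_+\wedge H/K_+)\to X_K(n_+\wedge S^L).$$
So it induces an isomorphism of monoids on $\pi_0$. The target is a group by induction. For $K=H$ the group condition holds by assumption.

Thus $X\in\mathcal L'$, and under (6.2) it corresponds to a functor with connective values. A map of connective spectra is an equivalence if and only if $\Omega^\infty$ of it is. So Lemma 6.4 and (6.2) identify very special Γ-spaces with the objects of $\mathcal L^w$ that have connective values. By Proposition 6.3 and Lemma 6.1, these form $\mathcal D_{\ge0}$.

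Now let $X$ be merely special. Finite products commute with sifted colimits, so $n_+\mapsto X_H(n_+\wedge A)$ is a commutative monoid for every $A$. This lifts $X$ to a functor from $\mathcal W$ to commutative monoids. Let $X^{\rm gp}$ be its pointwise group completion.

Group completion preserves sifted colimits and finite products, so $X^{\rm gp}$ is a Γ-space satisfying (S1). The maps in (S2) are equivalences of commutative monoids, and they remain equivalences after group completion. Hence $X^{\rm gp}$ is very special, and the corresponding spectrum has the required property. ∎
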